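\documentclass[11pt,reqno,a4paper,oneside]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\mR}{\mathbf{R}}
\newcommand{\mC}{\mathbf{C}}
\newcommand{\mT}{\mathbf{T}}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\av}[1]{\langle #1 \rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\mOp}{\mathrm{Op}}
\newcommand{\eps}{\varepsilon}
\newcommand{\negl}{O(\abs{c}^{-\infty})}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\title[Determining Periodic Potentials]{Determining Periodic Magnetic and
Electric Potentials \\ from Band Functions and Fermi Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
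We show that in dimensions $n \geq 3$ the band functions of a periodic
magnetic Schr\"odinger operator determine the magnetic field and the
electric potential up to translation and reflection, provided that the
magnetic potential is generic in $C^\infty$. When there is no magnetic
field, a generic electric potential is already determined by its Fermi
variety at a single energy. In both results the coefficients of the
competing operator only need to be smooth and real. The proofs carry a
smoothing and pseudodifferential conjugation argument from inverse
boundary problems over to large complex quasimomenta.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma \subseteq \mR^n$, $n \geq 3$, be a lattice, let
$\mT = \mR^n/\Gamma$, and let $\Lambda$ be the dual lattice, consisting of
those $b$ for which $e^{ib \cdot x}$ is $\Gamma$-periodic. This article
treats two inverse spectral problems for the operator
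\begin{equation*}
H_{W,V} = (D+W)^2 + V,
\end{equation*}
where $D = -i\nabla$, $W \in C^\infty(\mT;\mR^n)$ and
$V \in C^\infty(\mT;\mR)$. For a quasimomentum $k \in \mC^n$ we let
$H_{W,V}(k) = (D+k+W)^2+V$, acting in $L^2(\mT)$ with domain $H^2(\mT)$.
For real $k$ its eigenvalues $\lambda_1(k) \leq \lambda_2(k) \leq \dots$
are called the band functions, or the Floquet spectrum, of $H_{W,V}$. See
\cite{kuchment} for background.

The first problem is to recover the coefficients from the band functions.
These do not change if $W$ is replaced by $W + \nabla g + m$, where
$g \in C^\infty(\mT;\mR)$ and $m \in \Lambda$. Nor do they change if $W$
and $V$ are both composed with a translation or with $x \mapsto -x$. For
the reflection one uses the antiunitary map
$u(x) \mapsto \overline{u(-x)}$.

Some coefficients admit many more isospectral partners. If $W=0$ and $V$
depends on one variable, then $V$ can be moved along an isospectral torus
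of Hill's equation, which in general has infinite dimension
\cite{mckeantrubowitz}. The question, which goes back to Eskin, Ralston
and Trubowitz \cite{ert} when $W=0$, is whether the obvious symmetries are
the only obstruction for generic coefficients in several variables. Our
first theorem gives a positive answer for magnetic operators. A set is
called residual if it contains a countable intersection of open dense
sets.

\begin{thm} \label{thm:magnetic}
There is a residual set $\mathcal{G}_1 \subseteq C^\infty(\mT;\mR^n)$ with
the following property. Let $W \in \mathcal{G}_1$, and let
$\tilde W \in C^\infty(\mT;\mR^n)$ and
$V, \tilde V \in C^\infty(\mT;\mR)$ be arbitrary. If $H_{W,V}$ and
$H_{\tilde W,\tilde V}$ have the same band functions, then
\begin{equation*}
\tilde W(x) = W(\pm x+x_0) + \nabla g(x) + m, \qquad
\tilde V(x) = V(\pm x + x_0)
\end{equation*}
for one choice of the sign and some $x_0 \in \mR^n$,
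$g \in C^\infty(\mT;\mR)$, $m \in \Lambda$.
\end{thm}

The closest result known to us is due to Eskin \cite{eskin}. He found
spectral invariants for periodic vector potentials in the plane, and
deduced rigidity of isospectral deformations for generic even real
analytic coefficients. Magnetic fields with nonzero flux lead to a
different problem, for which see \cite{guillemin}.

Our method comes from the work of Knudsen and Salo \cite{knudsensalo} on
partial boundary measurements, which builds on the conjugation technique
of Nakamura and Uhlmann \cite{nakamurauhlmann}. There the first order term
is smoothed at a scale tied to the large parameter in a Carleman weight.
The smooth part is then removed by a pair of operators of order zero,
whose symbols solve a transport equation near the characteristic set. We
apply this scheme on the torus, with a linear weight pointing in a
Diophantine direction, and continue it to all orders. The transport
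equations can now be solved only up to constants, and these constants turn
out to be spectral invariants. Conjugation on the torus was used by
Sobolev \cite{sobolev} to prove absolute continuity by the complex
quasimomentum method of Thomas \cite{thomas}, and a related gauge
transform for real quasimomenta appears in \cite{parnovskisobolev}.

The second problem uses one energy only. The Fermi variety at
$\lambda \in \mC$ is the analytic set
\begin{equation*}
F_\lambda(W,V) = \{ k \in \mC^n \colon H_{W,V}(k) - \lambda
\text{ is not invertible} \}.
\end{equation*}
The band functions determine $F_\lambda$ for every $\lambda$. For electric
potentials we show that any one of these varieties is enough.

\begin{thm} \label{thm:fermi}
There is a residual set $\mathcal{G}_2 \subseteq C^\infty(\mT;\mR)$ with
the following property. Let $V \in \mathcal{G}_2$, and let
$\tilde V \in C^\infty(\mT;\mR)$ be arbitrary. If
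\begin{equation*}
F_\lambda(0,V) \subseteq F_\lambda(0,\tilde V) \quad
\text{for one } \lambda \in \mC,
\end{equation*}
then $\tilde V(x) = V(\pm x + x_0)$ for one choice of the sign and some
$x_0 \in \mR^n$.
\end{thm}

Earlier uniqueness results for nonconstant potentials use, as far as we
know, spectral data at all energies. Rigidity and uniqueness for certain
classes of analytic potentials, dense in $C^\infty$ when $n=2$, are proved
in \cite{ert}, see also \cite{waters}. Separable potentials are studied in
\cite{gordonkappeler}, and Veliev \cite{veliev} reconstructs a dense class
of trigonometric polynomials in three dimensions from the band functions.
The three invariants in Proposition \ref{prop:electricinv} are versions of
invariants found in \cite{ert} and \cite{veliev}, and the point here is
that they can be read off from one energy. The idea of fixing the phases
of Fourier coefficients by triple products is used in \cite{veliev} and is
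classical in crystallography. At a single energy, B\"attig, Kn\"orrer and
Trubowitz \cite{bkt} described the Fermi variety at infinity for $n=3$,
and showed that a real potential with a spherical Fermi surface is
constant. For discrete operators we mention \cite{gkt}, \cite{liufermi}
and \cite{bfl}. Irreducibility of the Bloch variety has recently been
proved in \cite{liubloch}, but no irreducibility statement is needed
below.

The sets $\mathcal{G}_1$ and $\mathcal{G}_2$ are given by explicit
conditions. The main one is that the Fourier series contains many isolated
groups of three high frequencies. The invariants force the competitor to
contain similar groups, and each group measures a triple product of low
Fourier coefficients. We do not claim that these sets are open, and we do
not treat $n=2$ or magnetic fields at a single energy.

Section \ref{sec:prelim} collects notation and two elementary lemmas. The
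transport equations are solved in Section \ref{sec:transport}, and the
conjugation is carried out in Section \ref{sec:conj}. In Section
\ref{sec:inv} we extract invariants attached to rational lines and planes,
and Section \ref{sec:generic} shows how to use them for generic
coefficients. Sections \ref{sec:magnetic} and \ref{sec:fermi} contain the
proofs of the two theorems.

\section{Preliminaries} \label{sec:prelim}

The mean value of $f$ over $\mT$ is written $\av{f}$. We put
$\norm{f} = \av{\abs{f}^2}^{1/2}$ and denote the Fourier coefficients by
$f[b] = \av{f e^{-ib\cdot x}}$, $b \in \Lambda$. The dot product is
bilinear, and $\zeta^2 = \zeta \cdot \zeta$. We write $A \lesssim B$ if
$A \leq CB$ with $C$ independent of the large or small parameter under
discussion.

A subspace $E \subseteq \mR^n$ is rational if it is spanned by vectors of
$\Lambda$. The letters $L$ and $\Pi$ always denote rational lines and
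planes, and $e_L$ is a unit vector in $L$. We split
\begin{equation*}
f = \av{f} + f_E + f^E,
\end{equation*}
where $f_E$ has frequencies in $E \smallsetminus \{0\}$ and $f^E$ has
frequencies outside $E$.

A vector field is called normalized if $\nabla \cdot W = 0$ and
$\av{W} = 0$. Then $W_L$ takes values in $L^\perp$. Every smooth real $W$
can be written as $W^0 + \nabla g + \av{W}$ with a unique normalized
$W^0$, and
\begin{equation} \label{gauge}
F_\lambda(W,V) = F_\lambda(W^0,V) - \av{W}.
\end{equation}

\begin{lemma} \label{lemma:bands}
If $H_{W,V}$ and $H_{\tilde W,\tilde V}$ have the same band functions,
then $F_\lambda(W,V) = F_\lambda(\tilde W,\tilde V)$ for all
$\lambda \in \mC$.
\end{lemma}
\begin{proof}
Given $R$, take $\lambda_0$ so negative that
$(H_{W,V}(k)-\lambda_0)^{-1}$ exists for $\abs{k}<R$, and likewise for the
second operator. This resolvent is holomorphic in $k$ with values in the
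Schatten class of order $n$. The regularized determinant
$\det_n(I - (\lambda-\lambda_0)(H_{W,V}(k)-\lambda_0)^{-1})$ is therefore
holomorphic, and it vanishes exactly on $F_\lambda(W,V)$, see
\cite[Chapter 9]{simon}. For real $k$ it depends only on the band
functions. Hence the two determinants agree for $\abs{k}<R$.
\end{proof}

Let $E \neq \mR^n$ be rational. A real vector $\theta \in E^\perp$ is
Diophantine modulo $E$ if for some $\kappa, A > 0$
\begin{equation} \label{dioph}
\abs{b \cdot \theta} \geq \kappa \abs{b}^{-A}, \qquad
b \in \Lambda \smallsetminus E.
\end{equation}
If $E = \{0\}$ we simply say that $\theta$ is Diophantine.

\begin{lemma} \label{lemma:dioph}
(a) Almost every $\theta \in E^\perp$ is Diophantine modulo $E$. If
$E = \mR c$ with $0 \neq c \in \Lambda$, then the set of
$\theta \in E^\perp$, $\abs{\theta} \leq 2$, for which \eqref{dioph} fails
with $\kappa = \abs{c}^{-2}$ and $A = n+1$ has measure $O(\abs{c}^{-1})$.

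(b) Let $\theta$ be Diophantine modulo $E$ and let $\nu \in E$. There are
$\kappa', A' > 0$ and a sequence of positive numbers $t \to 0$ along which
\begin{equation*}
\abs{b \cdot (\theta+t\nu)} \geq \kappa' \abs{b}^{-A'}, \qquad
b \in \Lambda \smallsetminus E.
\end{equation*}
\end{lemma}
\begin{proof}
The distance from $\Lambda \smallsetminus E$ to $E$ is a positive number
$d$. If $E = \mR c$ then $d \gtrsim \abs{c}^{-1}$, because areas of
lattice parallelograms are bounded from below. For $A = n+1$, each $b$
excludes a part of the ball of measure
$O(\kappa d^{-1} \abs{b}^{-n-1})$. Summing over $b$ gives (a).

For (b) let $A' = A+n+1$, and let $\kappa'$ be small. If the inequality
fails for some $b$ and some $t \in (0,t_0)$, then
$t_0 \abs{b\cdot\nu} \geq \frac{\kappa}{2}\abs{b}^{-A}$. The set of such
$t$ thus has length at most $4t_0 \kappa' \kappa^{-1}\abs{b}^{-n-1}$. For
$\kappa'$ small, independently of $t_0$, these lengths add up to less than
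$t_0$.
\end{proof}

\section{Transport equations} \label{sec:transport}

The symbols of the conjugating operators will be approximate Bloch
solutions $e^{i\phi}$, which we now construct. Let $W$ be normalized. Then
\begin{equation} \label{riccati}
e^{-i\phi} H_{W,V}(\zeta) (e^{i\phi})
= (\zeta + \nabla\phi + W)^2 - i\Delta\phi + V.
\end{equation}
Call $\zeta \in \mC^n$ admissible if its real or imaginary part is
Diophantine. For such $\zeta$ we define $T = T_\zeta$ on $C^\infty(\mT)$
by
\begin{equation*}
(Tf)[b] = \frac{f[b]}{i\zeta\cdot b} \quad (b \neq 0), \qquad
(Tf)[0] = 0.
\end{equation*}
Thus $\zeta\cdot\nabla Tf = f - \av{f}$ and $\av{f\,Tg} = -\av{g\,Tf}$. We
use the same formula for other $\zeta$ whenever $\abs{\zeta \cdot b}^{-1}$
is polynomially bounded on the frequencies of $f$.

The first order term is removed by the choice
\begin{equation*}
\phi_0 = -T(\zeta\cdot W), \qquad U = W + \nabla\phi_0,
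\end{equation*}
for which $\zeta \cdot U = 0$. We continue with
\begin{equation} \label{recursion}
\begin{aligned}
G_0 &= U^2 - i\nabla\cdot U + V, \\
G_j &= 2U\cdot\nabla\phi_j - i\Delta\phi_j
 + \sum_{l=1}^{j-1} \nabla\phi_l\cdot\nabla\phi_{j-l}
 \qquad (j \geq 1), \\
\phi_{j+1} &= -\tfrac12 T G_j, \qquad \mu_j(\zeta) = \av{G_j}.
\end{aligned}
\end{equation}
The quantities $\phi_j$, $G_j$ and $\mu_j$ are homogeneous of degree $-j$
in $\zeta$. If $\phi = \phi_0 + \dots + \phi_{N+1}$, then \eqref{riccati}
is equal to
\begin{equation} \label{expansion}
\zeta^2 + \sum_{j=0}^N \mu_j(\zeta) + G_{N+1}
+ \sum_{\substack{1 \leq l,l' \leq N+1 \\ l+l' > N+1}}
\nabla\phi_l\cdot\nabla\phi_{l'}.
\end{equation}

\begin{lemma} \label{lemma:mu}
Let $Y = -T(\nabla\cdot U)$ and $\Phi = -\frac12 T(U^2+V)$. Then
\begin{gather*}
\mu_0 = \av{U^2+V}, \qquad \mu_1 = \av{Y(U^2+V)}, \\
\mu_2 = \av{\tfrac14(\nabla Y)^2 + (\nabla\Phi)^2 + 2YU\cdot\nabla\Phi}.
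\end{gather*}
If $W = 0$, then $\mu_1 = \mu_3 = 0$, and with $Z = \frac12 T^2\Delta V$
one has
\begin{equation*}
\mu_2 = \sum_L \frac{\norm{V_L}^2}{4(e_L\cdot\zeta)^2}, \qquad
\mu_4 = \av{\tfrac14(\nabla Z)^2 + Z(\nabla\Phi)^2}.
\end{equation*}
\end{lemma}
\begin{proof}
Integration by parts gives $\av{2U\cdot\nabla\phi_{j+1}} = \av{YG_j}$.
Since $\nabla\cdot U = -\zeta\cdot\nabla Y$, both $\av{Y\nabla\cdot U}$
and $\av{YU\cdot\nabla Y}$ vanish. This proves the formula for $\mu_1$.
Next,
\begin{equation*}
\mu_2 = \av{YG_1 + (\nabla\phi_1)^2}
= \av{2YU\cdot\nabla\phi_1 + i\nabla Y\cdot\nabla\phi_1
+ (\nabla\phi_1)^2},
\end{equation*}
and we insert $\phi_1 = \Phi - \frac{i}{2}Y$.

If $W=0$, then $U = 0$, $Y=0$, $\phi_1 = \Phi$, $Z = -T\Delta\Phi$ and
$\phi_2 = -\frac{i}{2}Z$. Parseval's identity gives $\mu_2$. Further
$\mu_3 = 2\av{\nabla\Phi\cdot\nabla\phi_2}
= -i\av{\Delta\Phi\, T\Delta\Phi} = 0$. Finally
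$\mu_4 = \av{(\nabla\phi_2)^2 + ZG_2}$, where
$G_2 = -\frac12\Delta Z + (\nabla\Phi)^2$.
\end{proof}

\section{Pseudodifferential conjugation} \label{sec:conj}

From now on a tilde marks the objects formed from $(\tilde W,\tilde V)$.
The purpose of this section is to show that the $\mu_j$ are spectral
invariants.

\begin{prop} \label{prop:mu}
Let $W$ and $\tilde W$ be normalized.

(a) Suppose that
$F_\lambda(W,V) + k_0 \subseteq F_\lambda(\tilde W,\tilde V)$ for some
$k_0 \in \mR^n$ and all $\lambda \in \mC$. Then $k_0 \in \Lambda$, and
$\mu_j(\zeta) = \tilde\mu_j(\zeta)$ for all $j$ and all admissible
$\zeta$.

(b) Suppose that $W = \tilde W = 0$ and that
$F_\lambda(0,V) \subseteq F_\lambda(0,\tilde V)$ for one $\lambda$. Then
$\av{V} = \av{\tilde V}$, and $\mu_2(\zeta) = \tilde\mu_2(\zeta)$ for all
admissible $\zeta$ with $\zeta^2=0$. If in addition
$\norm{V_L} = \norm{\tilde V_L}$ for all $L$, then also
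$\mu_4(\zeta) = \tilde\mu_4(\zeta)$ for these $\zeta$.
\end{prop}

In case (b) we put $k_0=0$. By homogeneity it is enough to consider a
point $\zeta_0$ for which $\theta = \im\zeta_0$ is a Diophantine unit
vector, with exponent $A$ in \eqref{dioph}. Fix an integer $r \geq 1$ and
put
\begin{equation*}
N = n+r+2, \qquad M = 4\abs{\zeta_0}+4, \qquad \sigma = \frac{1}{4A+4}.
\end{equation*}
The large parameter is $\tau$. All estimates will be uniform for
$\abs{\lambda} \leq (M\tau/4)^2$ and for $k$ in the ball
$B = \{ \abs{k-\tau\zeta_0} < \abs{k_0}+2 \}$.

The small divisors $\zeta\cdot b$ vanish on a dense set, so the $\phi_j$
are not holomorphic in $\zeta$. This is the reason for smoothing. Let
$W^\sharp$ and $V^\sharp$ be the parts of $W$ and $V$ with frequencies
$\abs{b} \leq \tau^\sigma$. The remainders are $O(\tau^{-\infty})$ in
$C^\infty$. Let $\phi_j^\sharp$ and $\mu_j^\sharp$ be formed from
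$(W^\sharp,V^\sharp)$. For $j \leq N+1$ these involve only frequencies
$\abs{b} \leq (N+3)\tau^\sigma$. For such $b \neq 0$ we have
$\abs{\zeta\cdot b} \gtrsim \tau\abs{b}^{-A}$ throughout
\begin{equation*}
\Omega = \{ \zeta \in \mC^n \colon \abs{\re\zeta} < 6M\tau, \
\abs{\im\zeta - \tau\theta} < 2\tau^{1/2} \},
\end{equation*}
so $\phi_j^\sharp$ and $\mu_j^\sharp$ are holomorphic in $\Omega$.

For a family $a$ of functions on $\mT$ put
\begin{equation*}
\abs{a}_s = \sum_{b \in \Lambda} (1+\abs{b})^s \sup \abs{a[b]},
\end{equation*}
the supremum being taken over the family. These norms are
submultiplicative. On families indexed by $\zeta \in \Omega$, with
frequencies as above, we have
$\abs{Ta}_s \lesssim \tau^{-1}\abs{a}_{s+A}$. Induction gives
$\abs{\phi_j^\sharp}_s \lesssim \tau^{-j}$ for every $s$. Together with
the Cauchy estimates, this shows that
\begin{equation} \label{muest}
\mu_j^\sharp = O(\tau^{-j}), \qquad
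\nabla_\zeta\mu_j^\sharp = O(\tau^{-j-1/2})
\end{equation}
when $\abs{\re\zeta} \leq 3M\tau$ and
$\abs{\im\zeta-\tau\theta} \leq \tau^{1/2}$. Since $\mu_j(\zeta_0)$ is a
continuous polynomial in $(W,V)$, we also have
\begin{equation} \label{mulimit}
\mu_j^\sharp(\tau\zeta_0) = \tau^{-j}\mu_j(\zeta_0) + O(\tau^{-\infty}).
\end{equation}

Set $\phi = \phi_0^\sharp + \dots + \phi_{N+1}^\sharp$,
$\mu = \mu_0^\sharp + \dots + \mu_N^\sharp$ and
\begin{equation*}
p(\zeta) = \zeta^2 + \mu(\zeta) - \lambda.
\end{equation*}
Let $P(k)$ be the Fourier multiplier which multiplies $e^{im\cdot x}$ by
\begin{equation*}
p_m = \begin{cases} p(k+m), & \abs{m} \leq M\tau, \\
(k+m)^2-\lambda, & \abs{m} > M\tau. \end{cases}
\end{equation*}
In the second case $\abs{p_m} \geq \abs{m}^2/4$, because
$\abs{k} \leq M\tau/4$. The next lemma is modelled on
\cite[Lemma 5.2]{knudsensalo}.

\begin{lemma} \label{lemma:conj}
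For large $\tau$ there are operators $C$, $C'$ and $S$, holomorphic in
$k \in B$, such that $C$ is invertible on $H^2(\mT)$, $C'$ is invertible
on $L^2(\mT)$, and
\begin{equation*}
(H_{W,V}(k)-\lambda)C = C'(P+S), \qquad
\norm{S}_{L^2\to L^2} \leq \tau^{-N}.
\end{equation*}
\end{lemma}
\begin{proof}
For a symbol $a = (a_m)_{m\in\Lambda}$ define
$\mOp(a)e^{im\cdot x} = a_m(x)e^{im\cdot x}$. Expanding $a_m$ in Fourier
series shows that $\norm{\mOp(a)}_{L^2\to L^2} \leq \abs{a}_0$, and that
$\mOp(a)\mOp(a') - \mOp(aa')$ has the symbol
\begin{equation} \label{composition}
\sum_b a'_m[b]\, e^{ib\cdot x} (a_{m+b}-a_m).
\end{equation}
Take $\chi \in C_c^\infty(\{\abs{\xi}<2M\})$ with $\chi = 1$ for
$\abs{\xi} \leq M$, and put
\begin{equation*}
\psi_m(x) = \chi(m/\tau)\,\phi(x,k+m), \qquad C = \mOp(e^{i\psi}).
\end{equation*}
We have $\abs{\psi}_s \lesssim 1$, and the Cauchy estimates give
$\abs{(\psi_{m+b}-\psi_m)_m}_0 \lesssim \tau^{-1/2}\abs{b}$. The symbols
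$e^{\pm i\psi}$ satisfy the same bounds. By \eqref{composition},
$\mOp(e^{\pm i\psi})\mOp(e^{\mp i\psi}) = I + O(\tau^{-1/2})$, so $C$ has
a uniformly bounded inverse on $L^2$. As $C-I$ has finite rank and smooth
range, $C$ is also invertible on $H^2$.

By \eqref{riccati}, $(H_{W,V}(k)-\lambda)C = \mOp(qe^{i\psi})$ with
\begin{equation*}
q_m = (k+m+\nabla\psi_m+W)^2 - i\Delta\psi_m + V - \lambda.
\end{equation*}
For $\abs{m} \leq M\tau$, \eqref{expansion} gives
$q_m = p_m + O(\tau^{-N-1})$. For $\abs{m}>M\tau$ we have
$q_m/p_m = 1 + O(\tau^{-1})$. Both estimates hold in the norm
$\abs{\,\cdot\,}_0$. Let $C'$ have the symbol $e^{i\psi_m}$ in the first
range and $e^{i\psi_m}q_m/p_m$ in the second. Then $C' = C + O(\tau^{-1})$
has a uniformly bounded inverse, and
$(H_{W,V}(k)-\lambda)C - C'P = O(\tau^{-N-1})$ on $L^2$.
\end{proof}

Thus $F_\lambda$ lies very close to the hypersurfaces $\{p(k+m)=0\}$.
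There may be many of these near $\tau\zeta_0$, but only polynomially many,
and this allows us to single out one of them.

\begin{lemma} \label{lemma:match}
Let $\tau$ be large, and suppose that
$F_\lambda(W,V)+k_0 \subseteq F_\lambda(\tilde W,\tilde V)$. If
$\abs{\zeta_*-\tau\zeta_0} \leq 1$ and $p(\zeta_*)=0$, then
$k_0 \in \Lambda$ and $\mu(\zeta_*)-\tilde\mu(\zeta_*) = O(\tau^{-r})$.
\end{lemma}
\begin{proof}
In $B$ we have
\begin{equation} \label{gradp}
\nabla p = O(\tau), \qquad
\theta\cdot\nabla p = 2\tau\,\theta\cdot\zeta_0 + O(1), \qquad
\abs{\theta\cdot\zeta_0} \geq 1.
\end{equation}
Hence $\{p=0\}$ contains a holomorphic graph
$\zeta(z) = \zeta_* + z + s(z)\theta$, with $s(0)=0$ and
$\nabla s = O(1)$, over the ball
$B' = \{ z \in \mC^n \colon z\cdot\theta = 0,\ \abs{z}<\tau^{-r} \}$.

Consider on $B'$ the $O(\tau^n)$ functions
\begin{equation} \label{othersheets}
p(\zeta(z)+v) \ \text{ with } v = m, \qquad
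\tilde p(\zeta(z)+v) \ \text{ with } v = k_0+m,
\end{equation}
where $m \in \Lambda$, $\abs{m} \leq M\tau$ and $v \neq 0$. Note that
$\abs{v} \gtrsim 1$. Subtracting $p(\zeta(z)) = 0$ and using
\eqref{muest}, we see that each of them has the form
\begin{equation*}
g(z) = 2v\cdot\zeta(z) + v^2 + g_1(z), \qquad g_1 = O(1), \quad
\nabla g_1 = O(\tau^{-1/2}).
\end{equation*}
Suppose that $\abs{g} \leq 1$ at some point. Taking imaginary parts gives
$\abs{v\cdot\theta} \lesssim \abs{v}/\tau$. Therefore
$\nabla g = 2v' + O(\tau^{-1/2}\abs{v'})$ in $B'$, where $v'$ is the
projection of $v$ to $\theta^\perp$. On every complex line parallel to
$v'$ we obtain $\abs{g(z)-g(z')} \gtrsim \abs{z-z'}$. So in all cases the
set $\{\abs{g} \leq \tau^{-n-r}\}$ occupies a fraction $O(\tau^{-2n})$ of
$B'$. Consequently there is $\zeta_1 = \zeta(z)$ at which all functions
\eqref{othersheets} exceed $\tau^{-n-r}$ in modulus. On the disc
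$\{\zeta_1 + u\theta \colon u \in \mC,\ \abs{u} \leq \tau^{-N}\}$ the
corresponding values $p(k+v)$ and $\tilde p(k+v)$ vary by
$O(\tau^{1-N})$, so they exceed $2\tau^{-N}$ in modulus.

For $k$ in this disc, the block of $P+S$ on the frequencies $m \neq 0$ has
an inverse of norm at most $\tau^N$. By the Schur complement formula,
$P+S$ fails to be invertible exactly when $p(k)+s_1(k) = 0$, where $s_1$
is holomorphic and $\abs{s_1} \leq 2\tau^{-N}$. On the boundary of the
disc $\abs{p} \geq \tau^{1-N}$ by \eqref{gradp}. Rouch\'e's theorem and
Lemma \ref{lemma:conj} now give a point $k \in F_\lambda(W,V)$ in the
disc.

By assumption $k+k_0 \in F_\lambda(\tilde W,\tilde V)$. Lemma
\ref{lemma:conj} for the second operator, together with the Neumann
series, shows that $\abs{\tilde p(k+k_0+m)} \leq \tau^{-N}$ for some
$\abs{m} \leq M\tau$. This is possible only if $k_0+m = 0$. Then
$\mu(k)-\tilde\mu(k) = p(k)-\tilde p(k) = O(\tau^{1-N})$. Since
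$k-\zeta_* = O(\tau^{-r})$, the lemma follows from \eqref{muest}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mu}]
For (a), apply Lemma \ref{lemma:match} with $\zeta_* = \tau\zeta_0$ and
$\lambda = \zeta_*^2+\mu(\zeta_*)$. By \eqref{mulimit},
\begin{equation*}
\sum_{j=0}^N \tau^{-j}(\mu_j(\zeta_0)-\tilde\mu_j(\zeta_0))
= O(\tau^{-r}).
\end{equation*}
The terms with $j<r$ must vanish, and $r$ was arbitrary.

For (b), let $r=5$ and $\zeta_0^2 = 0$. Now $\lambda$ is fixed and
$p(\tau\zeta_0) = O(1)$, so by \eqref{gradp} there is a zero
$\zeta_* = \tau\zeta_0 + O(\tau^{-1})$ of $p$. We have
$\mu_0^\sharp = \av{V}$ and $\mu_1^\sharp = \mu_3^\sharp = 0$, and
\eqref{muest}, \eqref{mulimit} give
$\mu_j^\sharp(\zeta_*) = \tau^{-j}(\mu_j(\zeta_0)+o(1))$. Lemma
\ref{lemma:match} yields first $\av{V} = \av{\tilde V}$ and then
$\mu_2(\zeta_0) = \tilde\mu_2(\zeta_0)$. If
$\norm{V_L} = \norm{\tilde V_L}$ for all $L$, the formula in Lemma
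\ref{lemma:mu} shows that
$\mu_2^\sharp - \tilde\mu_2^\sharp = O(\tau^{-\infty})$ in all of
$\Omega$. Then also $\mu_4(\zeta_0) = \tilde\mu_4(\zeta_0)$.
\end{proof}

\section{Construction of invariants} \label{sec:inv}

The functions $\mu_j$ are singular where $\zeta$ is orthogonal to a
rational line $L$, and we now compute the leading singularities. If
$\zeta \cdot e_L = 0$, put
\begin{equation} \label{Kdef}
K_{L,\zeta}(f) = \av{f_L\,(\nabla T_\zeta f^L)^2}
= -\sum_{\substack{a+b+b'=0 \\ a \in L \smallsetminus \{0\},\ b \notin L}}
\frac{b\cdot b'}{(\zeta\cdot b)^2}\, f[a]f[b]f[b'].
\end{equation}
This is defined if $\re\zeta$ is Diophantine modulo $L$. It is also
defined if $f$ has frequencies in a plane $\Pi \supseteq L$ and $\zeta$ is
a unit vector in $\Pi\cap L^\perp$.

\begin{prop} \label{prop:magneticinv}
Under the hypothesis of Proposition \ref{prop:mu}(a), the following
quantities are the same for $(W,V)$ and $(\tilde W,\tilde V)$, for every
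$L$.
\begin{enumerate}
\item[(a)] $\norm{\theta\cdot W_L}$, for every $\theta\in\mR^n$.
\item[(b)] $\norm{\nabla\omega}^2 + 6\av{\omega^2 Q_L}$, where $\theta$ is
Diophantine modulo $L$ and
\begin{equation*}
\omega = \theta\cdot W_L, \qquad
Q = (W-\nabla T_\theta(\theta\cdot W^L))^2+V.
\end{equation*}
\item[(c)] $K_{L,\nu}(\eta\cdot W_\Pi)$, where $\Pi\supseteq L$, $\nu$ is
a unit vector in $\Pi\cap L^\perp$, and $\eta\in\Pi^\perp$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\theta$ be Diophantine modulo $L$, and let $\zeta = \theta+te_L$ with
$t\to0$ as in Lemma \ref{lemma:dioph}(b). These $\zeta$ are admissible,
and
\begin{equation} \label{Tsplit}
\nabla T_\zeta f = t^{-1}e_L f_L + \nabla T_\zeta f^L.
\end{equation}
The maps $f\mapsto T_\zeta f^L$ are equicontinuous on $C^\infty$ and
converge to $f \mapsto T_\theta f^L$. As $\zeta\cdot W_L = \omega$, we get
\begin{equation*}
U = U' - t^{-1}\omega e_L, \qquad Y = Y' + t^{-2}\omega,
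\end{equation*}
where $U' = W - \nabla T_\zeta(\zeta\cdot W^L)$ and $Y'$ converge in
$C^\infty$. The functions $Y'$ and $u = e_L\cdot U'$ have only frequencies
outside $L$. Hence the product of either of them with a function of
$e_L\cdot x$ has mean zero. With $Q' = (U')^2+V$, which tends to $Q$, we
have
\begin{gather*}
U^2+V = Q' - 2t^{-1}u\omega + t^{-2}\omega^2, \\
-2\nabla\Phi = e_L\big(t^{-1}Q'_L + t^{-3}(\omega^2)_L\big) + X,
\end{gather*}
where $X = O(t^{-1})$ has only frequencies outside $L$. Inserting this in
Lemma \ref{lemma:mu} gives
\begin{align*}
\mu_0 &= t^{-2}\av{\omega^2} + O(1), \\
\mu_1 &= t^{-4}\av{\omega^3} + t^{-2}\av{\omega Q'} + O(t^{-1}).
\end{align*}
The three terms of $\mu_2$ are
\begin{align*}
\av{\tfrac14(\nabla Y)^2} &= \tfrac14 t^{-4}\norm{\nabla\omega}^2+O(1), \\
\av{(\nabla\Phi)^2} &= \tfrac14 t^{-6}\norm{(\omega^2)_L}^2
 + \tfrac12 t^{-4}\av{\omega^2Q'_L} + O(t^{-2}), \\
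\av{2YU\cdot\nabla\Phi} &= t^{-6}\norm{(\omega^2)_L}^2
 + t^{-4}\av{\omega^2Q'_L} + O(t^{-3}).
\end{align*}
Since $\omega$ does not depend on $t$, we may compare powers of $t$ in the
identities $\mu_j = \tilde\mu_j$. It follows that $\norm{\omega}$,
$\av{\omega Q}$ and the quantity in (b) are the same for the two pairs.
Part (a) follows by continuity in $\theta$, because $W_L$ takes values in
$L^\perp$.

To prove (c), let $\eta$ be Diophantine modulo $\Pi$, and take
$\theta = \eta+t\nu$ with $t\to0$ as in Lemma \ref{lemma:dioph}(b). These
$\theta$ are Diophantine modulo $L$. With $f = \eta\cdot W_\Pi$ we have
$\omega\to f_L$ and
$t\nabla T_\theta(\theta\cdot W^L) \to \nabla T_\nu f^L$. Therefore
$t^2\av{\omega Q}\to K_{L,\nu}(f)$. This gives (c) for almost every
$\eta \in \Pi^\perp$, and then for all $\eta$ by continuity.
\end{proof}

For electric potentials the same computation can be done without leaving
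the cone $\zeta^2=0$. This uses $n\geq3$.

\begin{prop} \label{prop:electricinv}
Suppose that $F_\lambda(0,V)\subseteq F_\lambda(0,\tilde V)$ for one
$\lambda$. Then $\av{V}$ and, for every $L$, the quantities
\begin{equation*}
\norm{V_L}, \qquad \norm{\nabla V_L}^2+2\av{V_L^3}, \qquad
K_{L,\zeta}(V)
\end{equation*}
are the same for $V$ and $\tilde V$. Here $\zeta$ is any vector with
$\zeta^2 = \zeta\cdot e_L = 0$ whose real part is Diophantine modulo $L$.
\end{prop}
\begin{proof}
Such vectors $\zeta = \theta+i\xi$ exist since $\dim L^\perp \geq 2$. Put
\begin{equation*}
\zeta(t) = \theta+te_L+i(1+t^2/\abs{\theta}^2)^{1/2}\xi,
\end{equation*}
with $t\to0$ as in Lemma \ref{lemma:dioph}(b). Then $\zeta(t)$ is
admissible, $\zeta(t)^2 = 0$, and \eqref{Tsplit} holds for $\zeta(t)$. We
have $-2\nabla\Phi = t^{-1}e_LV_L+X$ and $Z = \frac12t^{-2}V_L+Z'$, where
$X$ and $Z'$ have frequencies outside $L$, converge in $C^\infty$, and
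$X\to\nabla T_\zeta V^L$. Lemma \ref{lemma:mu} gives
\begin{align*}
\mu_2 &= \tfrac14t^{-2}\norm{V_L}^2+O(1), \\
\mu_4 &= \tfrac1{16}t^{-4}\big(\norm{\nabla V_L}^2+2\av{V_L^3}\big)
+\tfrac18t^{-2}\av{V_LX^2}+O(t^{-1}).
\end{align*}
The first part of Proposition \ref{prop:mu}(b) shows that
$\norm{V_L} = \norm{\tilde V_L}$ for all $L$. The second part then applies
and gives the other two invariants.
\end{proof}

Once the magnetic potentials are known to agree, we will also use the
higher coefficients $\mu_j$.

\begin{lemma} \label{lemma:moments}
Under the hypothesis of Proposition \ref{prop:mu}(a), suppose that
$W = \tilde W$. Then $\av{V} = \av{\tilde V}$, and
$\av{q(W_L)(V-\tilde V)_L} = 0$ for every $L$ and every polynomial $q$ on
$L^\perp$.
\end{lemma}
\begin{proof}
A dot will denote the difference of the objects belonging to the two
pairs. The first claim is the identity $\dot\mu_0 = 0$. Let
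$\zeta = \theta+te_L$ and $\omega = \theta \cdot W_L$ be as in the proof
of Proposition \ref{prop:magneticinv}. We have $tU\to e_Lg_0$ with
$g_0 = -\omega$. Induction based on \eqref{recursion} and \eqref{Tsplit}
shows that for both pairs $t^{2j+1}\nabla\phi_j\to e_Lg_j$ in $C^\infty$,
where
\begin{equation*}
g_{j+1} = -\frac12\Big(\sum_{l=0}^j g_lg_{j-l}\Big)_L.
\end{equation*}
Next, $\dot G_0 = \dot V$, and for $j \geq 1$
\begin{equation*}
\dot G_j = 2U\cdot\nabla\dot\phi_j-i\Delta\dot\phi_j
+\sum_{l=1}^{j-1}\nabla\dot\phi_l\cdot
\nabla(\phi_{j-l}+\tilde\phi_{j-l}).
\end{equation*}
A second induction gives $t^{2j-1}\nabla\dot\phi_j\to e_Lh_j$ and
$t^{2j}\dot G_j\to2S_j$ for $j \geq 1$, where
\begin{equation*}
h_1 = -\tfrac12\dot V_L, \qquad S_j = \sum_{l=1}^jg_{j-l}h_l, \qquad
h_{j+1} = -(S_j)_L.
\end{equation*}
All these functions have frequencies in $L$. Since $\dot\mu_j = 0$ we have
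$\av{S_j} = 0$, and hence $h_{j+1} = -S_j$.

Introduce the formal power series $g = 1+\sum_{j\geq0}g_jz^{j+1}$ and
$h = \sum_{j\geq1}h_jz^{j-1}$. The two recursions say that
\begin{equation*}
g^2 = \beta(z)-2\omega z, \qquad gh = h_1,
\end{equation*}
where $\beta = 1+O(z^2)$ has constant coefficients. As $\av{h} = 0$,
\begin{equation*}
\sum_{j\geq0}\binom{-1/2}{j}\Big(\frac{-2z}{\beta(z)}\Big)^j
\av{\omega^jh_1} = 0.
\end{equation*}
Thus $\av{(\theta\cdot W_L)^j\dot V_L} = 0$ for all $j$ and almost all
$\theta\in L^\perp$. The powers of these linear forms span all polynomials
on $L^\perp$.
\end{proof}

\section{Generic coefficients} \label{sec:generic}

The cubic invariant \eqref{Kdef} is an infinite sum. In this section we
give a generic condition under which individual terms of it can be
isolated. Here $f$ belongs either to $C^\infty(\mT;\mR)$ or to the space
of normalized smooth real vector fields. A triangle is a triple
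$b_1,b_2,b_3\in\Lambda$ of points which are not collinear, and we write
$b_{jl} = b_l-b_j$.

\begin{definition}
A type consists of a triangle, a unit vector $\rho\in\mR^n$, and nonzero
amplitudes $w_1,w_2,w_3$. In the scalar case $w_j\in\mC$, and in the
vector case $w_j\in\mC^n$ with $w_j\cdot\rho = 0$. We say that $f$ has
\emph{probes} of this type if there is a sequence of triples $(c,R,\eps)$,
with $c\in\Lambda$, $\eps>0$, $R\to\infty$ and $c/\abs{c}\to\rho$, such
that the following holds for $c_j = c+b_j$.
\begin{enumerate}
\item[(i)] Each $c_j$ is primitive in $\Lambda$, and lies in no plane
spanned by two vectors of $\Lambda$ of length at most $R$.
\item[(ii)] $\eps^{-1}f[c_j]\to w_j$.
\item[(iii)] $\sum\abs{b}^2\abs{f[b]}^2<\eps^2e^{-\abs{c}}$, where the sum
is over all $\abs{b}>R$ other than $\pm c_1,\pm c_2,\pm c_3$.
\end{enumerate}
\end{definition}

Along such a sequence $\abs{c}\to\infty$ by (i), and $\eps = \negl$ by
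(ii) and the smoothness of $f$.

\begin{lemma} \label{lemma:residual}
The set of $f$ having probes of all types is residual.
\end{lemma}
\begin{proof}
Fix a type and an integer $s \geq 1$. Let $\mathcal{O}_s$ be the set of
$f$ for which some $(c,R,\eps)$ satisfies (i), (iii), $R>s$,
$\abs{c/\abs{c}-\rho}<1/s$ and $\abs{\eps^{-1}f[c_j]-w_j}<1/s$. This set
is open.

To see that it is dense, let $f_0$ be a trigonometric polynomial in the
space considered, and take $R>s$ larger than all its frequencies. In every
circular cone the primitive vectors have density
$(\sum_{l \geq 1}l^{-n})^{-1}>2/3$. The finitely many planes in (i) have
density zero, since $n\geq3$. Hence there are arbitrarily large $c$
satisfying (i), with direction as close to $\rho$ as we like. Let
$w_j' = w_j$ in the scalar case, and let $w_j'$ be the projection of $w_j$
to the complexification of $c_j^\perp$ in the vector case. Then
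$f_0+2\eps\re\sum_jw_j'e^{ic_j\cdot x}$ lies in $\mathcal{O}_s$ for every
$\eps>0$.

Finally, intersect the sets $\mathcal{O}_s$ over all $s$, all triangles,
and a countable dense set of $(\rho,w_1,w_2,w_3)$. By a diagonal argument,
any $f$ in the intersection has probes of all types.
\end{proof}

Fix a sequence of probes for $f$, and let $L_j = \mR c_j$. We may assume
that $R$ exceeds the sides of the triangle, so that these lines are
distinct. Call a line short if it contains a nonzero vector of $\Lambda$
of length at most $R$. Any function or vector field $g$ with mean zero
splits as
\begin{equation*}
g = g^{\mathrm{s}}+g^{\mathrm{p}}+g^{\mathrm{r}},
\end{equation*}
where $g^{\mathrm{s}}$ is the sum of the $g_L$ over short lines,
$g^{\mathrm{p}}$ has the frequencies $\pm c_j$, and $g^{\mathrm{r}}$ is
the rest.

\begin{lemma} \label{lemma:probe}
Let $f$ and $\tilde f$ be smooth and real with mean zero. Suppose that
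$\norm{f_L} = \norm{\tilde f_L}$ for all $L$, and that along a sequence of
probes for $f$
\begin{equation} \label{gradclose}
\norm{\nabla f_{L_j}}^2-\norm{\nabla\tilde f_{L_j}}^2 = \eps^2\negl,
\qquad j = 1,2,3.
\end{equation}

(a) For $g = f$ and for $g = \tilde f$ one has $g[c_j] = O(\eps)$ and
\begin{equation*}
\norm{g^{\mathrm{r}}}+\sum_j\norm{\nabla g^{\mathrm{r}}_{L_j}}
= \eps\,\negl.
\end{equation*}

(b) Let $g = \eta\cdot f_E$ or $g = \eta\cdot\tilde f_E$, where $E\ni c_1$
is a rational subspace and $\eta$ is a real unit vector ($\eta = 1$ in the
scalar case). Let $\zeta\cdot c_1 = 0$ and
$\abs{\zeta\cdot b}\gtrsim\abs{c}^{-2}\abs{b}^{-n-1}$ for
$b\in(\Lambda\cap E)\smallsetminus L_1$. Here $E$, $\eta$ and $\zeta$ may
vary along the sequence. Then
\begin{equation*}
K_{L_1,\zeta}(g) = 4\sum_{\substack{j = 2,3 \\ c_j\in E}}
\frac{b_{1j}\cdot c_j}{(\zeta\cdot b_{1j})^2}
\re\big(g[c_1]\,\overline{g[c_j]}\,g[b_{1j}]\big)+\eps^2\negl.
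\end{equation*}
The same holds after any permutation of the indices $1,2,3$.
\end{lemma}
\begin{proof}
For $f$, part (a) follows from (ii) and (iii). For $\tilde f$, the
equality of the norms $\norm{f_L}$ and $\norm{\tilde f_L}$ bounds
$\tilde f[c_j]$ and the contribution of the lines $L\neq L_j$ to
$\tilde f^{\mathrm{r}}$. Since $c_j$ is primitive,
\begin{equation*}
\norm{\nabla\tilde f_{L_j}}^2-\abs{c_j}^2\norm{\tilde f_{L_j}}^2
= \sum_{\abs{l}\geq2}(l^2-1)\abs{c_j}^2\abs{\tilde f[lc_j]}^2
\geq\tfrac34\norm{\nabla\tilde f^{\mathrm{r}}_{L_j}}^2.
\end{equation*}
By \eqref{gradclose} and (iii) the left side is $\eps^2\negl$. This proves
(a).

The function $g$ in (b) inherits the bounds in (a). Let $K(g_0,g_1,g_2)$
be the trilinear form obtained from \eqref{Kdef} by writing
$g_0[a]g_1[b]g_2[b']$, on functions with frequencies in $E$. It is
symmetric in $g_1$ and $g_2$, because $\zeta\cdot b' = -\zeta\cdot b$. As
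$\abs{b'}\lesssim\abs{a}\abs{b}$, the Cauchy--Schwarz inequality gives
\begin{equation*}
\abs{K(g_0,g_1,g_2)}\lesssim\abs{c}^4\norm{\nabla(g_0)_{L_1}}\,
\norm{g_2}\sum_b\abs{b}^{2n+4}\abs{g_1[b]}.
\end{equation*}
The last sum stays bounded when $g_1$ is any of the three parts of $g$,
and $\norm{\nabla g_{L_1}}\lesssim\eps\abs{c}$. Split the second and third
arguments of $K(g,g,g)$. The terms containing $g^{\mathrm{r}}$ are
$\eps^2\negl$ by (a), and so is $K(g,g^{\mathrm{p}},g^{\mathrm{p}})$ since
$\eps = \negl$. The term $K(g,g^{\mathrm{s}},g^{\mathrm{s}})$ vanishes by
(i). Using (a) once more, now in the first argument, we obtain
\begin{equation*}
K_{L_1,\zeta}(g) = 2K(g^{\mathrm{p}},g^{\mathrm{s}},g^{\mathrm{p}})
+\eps^2\negl.
\end{equation*}
In the remaining finite sum $a = \pm c_1$ and $b' = \pm c_j$ with
$j = 2,3$. The terms with $b = \pm(c_1+c_j)$ are $\eps^2\negl$ by
smoothness. The terms $(a,b,b') = \pm(c_1,b_{1j},-c_j)$ give the stated
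formula.
\end{proof}

Passing to the limit along the probes will give the following relation
between scalar functions.

\begin{definition}
Let $f,\tilde f\in C^\infty(\mT;\mR)$ have mean zero. We say that
$\tilde f$ \emph{matches} $f$ if $\norm{f} = \norm{\tilde f}$, and if for
every triangle and all $\alpha_1,\alpha_2,\alpha_3\in\mC$ of modulus one
there are $\tilde\alpha_1,\tilde\alpha_2,\tilde\alpha_3$ of modulus one
such that\begin{equation} \label{match}
\re\big(\alpha_j\overline{\alpha_l}\,f[b_{jl}]\big)
= \re\big(\tilde\alpha_j\overline{\tilde\alpha_l}\,\tilde f[b_{jl}]\big),
\qquad j\neq l.
\end{equation}
\end{definition}

Let $\Lambda_+$ contain one vector from each pair $\pm b\neq0$ in
$\Lambda$. A finite family of real functions has \emph{independent phases}
if the numbers $f[b]/\abs{f[b]}$, with $f$ in the family and
$b\in\Lambda_+$, are all defined, and no nontrivial finite product of
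their integer powers equals $1$.

\begin{lemma} \label{lemma:phase}
If $\tilde f$ matches $f$, then $\abs{f[b]} = \abs{\tilde f[b]}$ for all
$b$. If moreover $f$ has independent phases, then
$\tilde f(x) = f(\pm x+x_0)$ for some sign and some $x_0$.
\end{lemma}
\begin{proof}
Every $b\neq0$ is a side of a triangle, and \eqref{match} with suitable
$\alpha_j$ gives $\abs{f[b]}\leq\abs{\tilde f[b]}$. Equality follows from
$\norm{f} = \norm{\tilde f}$.

Now assume independence. Write $z_b = f[b]/\abs{f[b]}$, so that
$z_{-b} = z_b^{-1}$. For linearly independent $a,b\in\Lambda$ put
$\Psi(a,b) = z_az_b/z_{a+b}$. For the triangle $0,a,a+b$ the numbers
$u_{jl} = \alpha_j\overline{\alpha_l}z_{b_{jl}}$ satisfy
$u_{12}u_{23}u_{31} = \Psi(a,b)$. Choose the $\alpha_j$ so that
$u_{12} = u_{23} = 1$. Then \eqref{match} forces
$\tilde u_{12} = \tilde u_{23} = 1$, and the third side gives
$\re\tilde\Psi(a,b) = \re\Psi(a,b)$. Thus
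\begin{equation*}
\tilde\Psi(a,b) = \Psi(a,b)^{s(a,b)}, \qquad s(a,b) = \pm1,
\end{equation*}
and the sign is unique since $\Psi(a,b)^2\neq1$.

If $a,b,d$ are linearly independent, then
\begin{equation*}
\tilde\Psi(a,b)\tilde\Psi(a+b,d) = \tilde\Psi(b,d)\tilde\Psi(a,b+d).
\end{equation*}
Express both sides through the phases of $f$. The six frequencies which
occur are distinct up to sign, and comparing the exponents of $z_b$ gives
$s(a,b) = s(b,d)$. Given two independent pairs $(a,b)$ and $(a',b')$, we
can use $n \geq 3$ to choose $d$ and $d'$ in general position, and then
\begin{equation*}
s(a,b) = s(b,d) = s(d,d') = s(b',d) = s(a',b').
\end{equation*}
Hence $s$ is constant. Replacing $\tilde f(x)$ by $\tilde f(-x)$ if
necessary, we may assume that $s = 1$.

Then $y_b = \tilde z_b/z_b$ satisfies $y_{a+b} = y_ay_b$ for independent
$a,b$. If $a$ and $b$ are parallel and $a+b\neq0$, take $d$ off their line
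and compute $y_{a+b}y_d = y_ay_{b+d} = y_ay_by_d$. With $y_0 = 1$, it
follows that $y$ is a character of $\Lambda$, that is,
$y_b = e^{ib\cdot x_0}$.
\end{proof}

\section{Determining a magnetic field} \label{sec:magnetic}

We turn to Theorem \ref{thm:magnetic}. To apply Lemma \ref{lemma:phase} we
form scalar components of vector fields. A \emph{polarization} consists of
a unit vector $\rho$, neither parallel nor orthogonal to any nonzero
vector of $\Lambda$, and of a real unit vector $\eta_L$ orthogonal to
$\rho$ and to $L$, for each $L$. The corresponding component of $W$ is the
smooth real function
\begin{equation*}
f = \sum_L\eta_L\cdot W_L.
\end{equation*}

Fix three polarizations such that, for each $L$, no two of the three
vectors $\eta_L$ are parallel. This is possible whenever no nonzero vector
of $\Lambda$ lies in the span of two of the three vectors $\rho$, which is
the case for almost every choice. We define $\mathcal{G}_1$ as the set of
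vector fields whose normalized part $W$ satisfies the following
conditions.
\begin{enumerate}
\item[(G1)] $W$ has probes of all types.
\item[(G2)] The family of the three fixed components of $W$ has
independent phases.
\item[(G3)] For each $L$, with primitive generator $b$, the closed curve
in $L^\perp$ obtained by regarding $W_L$ as a function of $b\cdot x$
modulo $2\pi$ is injective outside a finite set.
\end{enumerate}

\begin{lemma} \label{lemma:G1}
The set $\mathcal{G}_1$ is residual.
\end{lemma}
\begin{proof}
Since normalization is a continuous linear projection, it is enough to
work in the space of normalized fields. Lemma \ref{lemma:residual} takes
care of (G1).

For (G2), each condition $\eta_L\cdot W[b]\neq0$ is open and dense. A
relation among the phases says that a certain product of integer powers of
the linear forms $\eta_L\cdot W[b]$ is a positive number. These forms
depend on finitely many free complex vectors $W[b]\perp b$,
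$b\in\Lambda_+$, and no two of them are proportional. The product is
therefore a nonconstant rational function. By the open mapping theorem it
is positive only on a nowhere dense set, and there are countably many
relations to consider.

For (G3), we have $\dim L^\perp\geq2$. By Whitney's theorem, the
immersions of the circle into $L^\perp$ with normal crossings form an open
dense set, see \cite[Chapter III]{golubitskyguillemin}, and they have
finitely many multiple points. The map $W\mapsto W_L$ is a continuous
projection onto the curves with mean zero, and there are countably many
$L$.
\end{proof}

Assume now the hypotheses of Theorem \ref{thm:magnetic}. By Lemma
\ref{lemma:bands} and \eqref{gauge}, the normalized parts satisfy the
hypothesis of Proposition \ref{prop:mu}(a) with
$k_0 = \av{\tilde W}-\av{W}$. In particular $k_0\in\Lambda$, and this is
the vector $m$ in the theorem. For the rest of the section we replace $W$
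and $\tilde W$ by their normalized parts. The resulting operators again
have equal band functions.

\begin{lemma} \label{lemma:W}
$\tilde W(x) = W(\pm x+x_0)$ for some sign and some $x_0$.
\end{lemma}
\begin{proof}
In Steps 1 to 3 we fix an arbitrary polarization and show that the
component $\tilde f$ of $\tilde W$ matches the component $f$ of $W$.

\medskip
\noindent\emph{Step 1}.
Proposition \ref{prop:magneticinv}(a) gives $\norm{f} = \norm{\tilde f}$,
and $\norm{W_L} = \norm{\tilde W_L}$ for all $L$. Let a triangle and
numbers $\alpha_j$ of modulus one be given. Write $\eta_{jl}$ for the
vector $\eta_L$ with $L = \mR b_{jl}$, and choose a real unit vector
$v\perp\rho$ such that all $\eta_{jl}\cdot v\neq0$. By (G1), $W$ has
probes with this triangle, direction $\rho$ and amplitudes
$w_j = \alpha_jv$.

\medskip
\noindent\emph{Step 2}.
We verify \eqref{gradclose} for $W$ and $\tilde W$. Let $L = L_j$. By
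Lemma \ref{lemma:dioph}(a), outside a set of measure $o(1)$ the vectors
$\theta\in L^\perp$ with $\abs{\theta}\leq2$ satisfy \eqref{dioph} with
$\kappa = \abs{c_j}^{-2}$ and $A = n+1$. For such $\theta$, the functions
$Q$ and $\tilde Q$ in Proposition \ref{prop:magneticinv}(b) are
$O(\abs{c}^4)$ in every $C^s$ norm. The frequencies of $Q_L$ and
$\tilde Q_L$ have length at least $\abs{c_j}$, so these functions are
$\negl$ uniformly. As $\norm{\omega} = \norm{\tilde\omega} = O(\eps)$, we
get
\begin{equation*}
\norm{\nabla(\theta\cdot W_L)}^2-\norm{\nabla(\theta\cdot\tilde W_L)}^2
= \eps^2\negl.
\end{equation*}
The left side is a quadratic form in $\theta$, and the bound holds on a
subset of the ball of nearly full measure. The coefficients of the form
therefore satisfy the same bound, and taking the trace gives
\eqref{gradclose}.

\medskip
\noindent\emph{Step 3}.
Pass to a subsequence for which $\eps^{-1}\tilde W[c_j]\to\tilde w_j$.
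Lemma \ref{lemma:probe}(a) and Proposition \ref{prop:magneticinv}(a) show
that $\abs{\theta\cdot\tilde w_j} = \abs{\theta\cdot v}$ for all real
$\theta$. Hence $\tilde w_j = \tilde\alpha_jv$ with
$\abs{\tilde\alpha_j} = 1$.

Let $\Pi$ be spanned by $c_1$ and $c_2$. It does not contain $c_3$, for
otherwise it would be spanned by $b_{12}$ and $b_{13}$, contrary to (i).
As $\Pi$ converges to the span of $\rho$ and $b_{12}$, there are unit
vectors $\eta\in\Pi^\perp$ converging to $\eta_{12}$. Let $\nu$ be a unit
vector in $\Pi\cap L_1^\perp$. For
$b\in(\Lambda\cap\Pi)\smallsetminus L_1$ the number $\abs{\nu\cdot b}$ is
the distance from $b$ to $L_1$, which is $\gtrsim\abs{c}^{-1}$. We may
thus apply Lemma \ref{lemma:probe}(b) to both sides of the identity
\begin{equation*}
K_{L_1,\nu}(\eta\cdot W_\Pi) = K_{L_1,\nu}(\eta\cdot\tilde W_\Pi)
\end{equation*}
from Proposition \ref{prop:magneticinv}(c). Only the term $j = 2$ occurs.
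Its weight $(b_{12}\cdot c_2)/(\nu\cdot b_{12})^2$ has modulus
$\gtrsim\abs{c}$, since $\rho\cdot b_{12}\neq0$. Divide by this weight and
by $\eps^2$, take the limit, and cancel $(\eta_{12}\cdot v)^2$. The result
is \eqref{match} for the side $b_{12}$. The other sides are treated in the
same way, so $\tilde f$ matches $f$.

\medskip
\noindent\emph{Step 4}.
Fix $b\neq0$ and $L = \mR b$. As the polarization varies, the vectors
$\eta_L$ are dense in the unit sphere of $L^\perp$. The first part of
Lemma \ref{lemma:phase} therefore gives
$\abs{\eta\cdot W[b]} = \abs{\eta\cdot\tilde W[b]}$ for all real $\eta$.
If $X$ is the real $n\times2$ matrix with columns $\re W[b]$ and
$\im W[b]$, this says that $XX^t = \tilde X\tilde X^t$. Hence
$\tilde X = XO$ for an orthogonal $2\times2$ matrix $O$, which means that
\begin{equation} \label{alternative}
\tilde W[b] = \beta_bW[b] \quad\text{or}\quad
\tilde W[b] = \beta_b\overline{W[b]}, \qquad \abs{\beta_b} = 1.
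\end{equation}

\medskip
\noindent\emph{Step 5}.
By (G2), the second part of Lemma \ref{lemma:phase} applies to each of the
three fixed components. Two of them, with phases $z_b$ and $z_b'$, give
the same sign. Replacing $\tilde W(x)$ by $\tilde W(-x)$ if necessary,
which preserves \eqref{alternative}, we have
\begin{equation*}
\tilde z_b = e^{ib\cdot x_0}z_b, \qquad
\tilde z_b' = e^{ib\cdot x_0'}z_b'.
\end{equation*}
The character $y_b = e^{ib\cdot(x_0-x_0')}$ equals $1$ in the first case
of \eqref{alternative} and $(z_b'/z_b)^2$ in the second. Suppose that the
second case occurs for some $b$, and take $a$ not parallel to $b$. Then
$y_ay_b = y_{a+b}$ is a relation among the phases in which $z_b$ occurs
with a nonzero exponent. This contradicts (G2). So the first case holds
for all $b$, and $\beta_b = \tilde z_b/z_b = e^{ib\cdot x_0}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:magnetic}]
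Translating and reflecting the pair $(\tilde W,\tilde V)$ does not change
its band functions. By Lemma \ref{lemma:W} we may therefore assume that
$\tilde W = W$, and it remains to show that $\tilde V = V$. Fix $L$, and
regard $W_L$ and $(V-\tilde V)_L$ as functions of a variable $s$ on the
circle, as in (G3). By Lemma \ref{lemma:moments} and the Weierstrass
theorem, the image of the measure $(V-\tilde V)_L\,ds$ under $W_L$ is
zero. This measure has no atoms, and $W_L$ is injective outside a finite
set. Hence $(V-\tilde V)_L = 0$. As this holds for all $L$ and
$\av{V} = \av{\tilde V}$, the potentials are equal.
\end{proof}

\section{Determining a potential at one energy} \label{sec:fermi}

We define $\mathcal{G}_2$ as the set of $V\in C^\infty(\mT;\mR)$ which
have probes of all types and independent phases. It is residual by Lemma
\ref{lemma:residual} and the argument given for (G2) in Lemma
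\ref{lemma:G1}. When $n=3$ there are only two null directions orthogonal
to a given line, so we can no longer separate the planes through that
line. Instead we use that the weights in Lemma \ref{lemma:probe}(b) are
now complex, while the unknowns are real.

\begin{proof}[Proof of Theorem \ref{thm:fermi}]
By Proposition \ref{prop:electricinv} the means of $V$ and $\tilde V$
agree, and after shifting $\lambda$ we may assume that they vanish. The
same proposition gives $\norm{V_L} = \norm{\tilde V_L}$ for all $L$. In
view of Lemma \ref{lemma:phase}, it is enough to show that $\tilde V$
matches $V$.

Let a triangle and numbers $\alpha_j$ of modulus one be given. Choose
orthonormal vectors $\rho,\theta_0,\xi_0$ so that $\rho$ is not orthogonal
to any side, and so that the projection of the triangle to the span of
$\theta_0$ and $\xi_0$ is nondegenerate and has no right angle. Almost
every orthonormal triple has these properties. With
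$\zeta_0 = \theta_0+i\xi_0$, the second property means that all
$\zeta_0\cdot b_{jl}$ are nonzero and that
\begin{equation} \label{nonreal}
\Big(\frac{\zeta_0\cdot b_{12}}{\zeta_0\cdot b_{13}}\Big)^2\notin\mR,
\end{equation}
and similarly at the other two vertices.

Take probes for $V$ with this triangle, direction $\rho$ and amplitudes
$\alpha_j$. For $L = L_j$ we have
\begin{equation*}
\abs{\av{\tilde V_L^3}}\leq
\norm{\tilde V_L}_{L^\infty}\norm{\tilde V_L}^2 = \eps^2\negl,
\end{equation*}
and likewise for $V$. The second invariant in Proposition
\ref{prop:electricinv} therefore gives \eqref{gradclose}. By Lemma
\ref{lemma:probe}(a) we may pass to a subsequence for which
$\eps^{-1}\tilde V[c_j]\to\tilde\alpha_j$, where
$\abs{\tilde\alpha_j} = 1$.

By Lemma \ref{lemma:dioph}(a) there are $\theta\in L_1^\perp$, converging
to $\theta_0$, which satisfy \eqref{dioph} with $\kappa = \abs{c_1}^{-2}$
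and $A = n+1$. Choose $\xi\to\xi_0$ orthogonal to $\theta$ and $c_1$, with
$\abs{\xi} = \abs{\theta}$, and let $\zeta = \theta+i\xi$. Proposition
\ref{prop:electricinv} gives $K_{L_1,\zeta}(V) = K_{L_1,\zeta}(\tilde V)$.
We apply Lemma \ref{lemma:probe}(b) with $E = \mR^n$, divide by
$\eps^2\abs{c}$, and take the limit. This yields
\begin{equation*}
\sum_{j = 2,3}\frac{\rho\cdot b_{1j}}{(\zeta_0\cdot b_{1j})^2}
\re\big(\alpha_1\overline{\alpha_j}\,V[b_{1j}]
-\tilde\alpha_1\overline{\tilde\alpha_j}\,\tilde V[b_{1j}]\big) = 0.
\end{equation*}
By \eqref{nonreal} the two weights are linearly independent over $\mR$, so
both real parts vanish. The same argument at the second vertex takes care
of the side $b_{23}$. Hence \eqref{match} holds, and $\tilde V$ matches
$V$.
\end{proof}

\end{document}
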